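\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{alg}{Algorithm}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{On Independent Sets and Transversals in Arbitrary Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an unbounded gain of Ajtai--Koml\'os--Pintz--Spencer--Szemer\'edi type holds with no sparsity assumption once the uniformity is large. Every $(r+1)$-uniform hypergraph $H$ with $n$ vertices and average degree $d\geq 2^r$ satisfies
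\[
\alpha(H)\geq\left(\frac{(\log r)^{1/2-o_r(1)}}{d}\right)^{1/r}n.
\]
This improves de Caen's 1983 bound for the hypergraph Tur\'an problem by an unbounded factor, for all cliques of order at least the square of the uniformity. We deduce it from an improvement of the Johnson--Lov\'asz--Stein covering theorem: every hypergraph of maximum degree $\Delta$ satisfies
\[
\tau\leq\bigl(\log\Delta-(\tfrac12-o_\Delta(1))\log\log\log\Delta\bigr)\tau^*.
\]
The transversal can be found in randomized polynomial time. The proof shows that random thinning followed by a cleaning step either saves points outright or produces a hypergraph in which almost all intersections are tiny.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main results}
A set of vertices of a hypergraph $H$ is \emph{independent} if it contains no edge, and $\alpha(H)$ denotes the largest size of such a set. When $H$ is $(r+1)$-uniform with $n$ vertices and average degree $d$, it is convenient to write
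\[
\alpha(H)=\left(\frac{\Gamma(H)}{d}\right)^{1/r}n .
\]
The general bounds of Spencer~\cite{Sp}, de Caen~\cite{dC}, and Caro and Tuza~\cite{CT} show, for large $d$, that $\Gamma(H)$ is at least an absolute constant. For example, de Caen's bound gives $\Gamma(H)\geq 1-\alpha(H)/n$.

Unbounded gains have come from forbidding local configurations. Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi~\cite{AKPSS} proved that $\Gamma(H)=\Omega_r(\log d)$ when $H$ is \emph{uncrowded}, meaning that it has no Berge cycle of length at most four. Duke, Lefmann and R\"odl~\cite{DLR} extended this to linear hypergraphs. Recently Yu and Zhang~\cite{YZ}, and independently Dhawan, Methuku and Vo (see~\cite{DMV}), sharpened the uncrowded bound to $\Gamma(H)\geq(1-o_d(1))(\log d)/r$.

Disjoint unions of cliques show that, for fixed $r$, some hypothesis is needed for a gain that grows with $d$. Our first result is that no hypothesis is needed for a gain that grows with $r$.

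\begin{theo}\label{thm:ind}
For every $\eta>0$ there exists $r_*$ such that, for all $r\geq r_*$, every $n$-vertex $(r+1)$-uniform hypergraph $H$ with average degree $d\geq 2^r$ satisfies
\[
\alpha(H)\geq\left(\frac{(\log r)^{1/2-\eta}}{d}\right)^{1/r}n.
\]
\end{theo}

Because of the exponent $1/r$, the change in $\alpha(H)$ is slight. The gain is an unbounded factor in the number of edges needed to destroy all independent sets of a given size, which is the quantity in Tur\'an's problem. Let $t(s,k)$ be the limit, as $n\to\infty$, of the least edge density of an $n$-vertex $k$-uniform hypergraph with no independent set of size $s$. Thus $1-t(s,k)$ is the Tur\'an density of the clique $K_s^{(k)}$; see~\cite{Si95}. De Caen~\cite{dC} proved that $t(s,k)\geq\binom{s-1}{k-1}^{-1}$, and to our knowledge no improvement by an unbounded factor was known. Pikhurko~\cite{Pi} showed that none is possible when $s-k$ is bounded. Large cliques behave differently.

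\begin{theo}\label{thm:turan}
There is an absolute constant $C$ such that, for every $\eta>0$, all sufficiently large $k$, and all $s\geq k^2$,
\[
(\log k)^{1/2-\eta}\leq\binom{s-1}{k-1}\,t(s,k)\leq Ck\log k .
\]
\end{theo}

Both lower bounds come from a theorem about covering. A \emph{transversal} is a set of vertices meeting every edge, and $\tau(H)$ is the least size of one. A \emph{fractional transversal} is a nonnegative weighting of the vertices in which every edge has weight at least $1$, and $\tau^*(H)$ is the least total weight of one. The classical bound of Johnson~\cite{Jo}, Lov\'asz~\cite{Lo} and Stein~\cite{St} is $\tau\leq(\log\Delta+1)\tau^*$, where $\Delta$ is the maximum degree. We show that the additive constant can be replaced by a term tending to $-\infty$.

\begin{theo}\label{thm:cover}
For every $\eta>0$ there exists $d_*$ such that the following holds for all $d\geq d_*$. If a hypergraph $H$ has a fractional transversal of total weight $N$ and has at most $dN$ edges, then
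\[
\tau(H)\leq\bigl(\log d-(\tfrac12-\eta)\log\log\log d\bigr)N .
\]
A transversal of at most this size can be found in randomized polynomial time.
\end{theo}

A hypergraph of maximum degree $\Delta$ has at most $\Delta\tau^*$ edges, so we may take $d=\Delta$ and $N=\tau^*$. In dual form, unweighted set cover with sets of size at most $\Delta$ has integrality gap and randomized approximation ratio at most
\[
\log\Delta-(\tfrac12-o(1))\log\log\log\Delta .
\]
The earlier improvements of the ratio that we know of, such as~\cite{DF,FY}, change only the additive constant. Trevisan~\cite{Tr} showed that achieving $\log\Delta-C\log\log\Delta$ is NP-hard for some constant $C$.

Applied to closed neighborhoods, Theorem~\ref{thm:cover} also shows that every $n$-vertex graph of minimum degree at least $d-1$ has a dominating set of size at most $(\log d-(\frac12-o(1))\log\log\log d)n/d$. The standard bound is $(\log d+1)n/d$~\cite[Theorem~1.2.2]{AS}.

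\subsection{Basic definitions and notation}
Logarithms are natural, and repeated edges are allowed. We write $\mu$ for Lebesgue measure on the line.

An \emph{interval system} on $[0,N)$ is a finite indexed family $\F$ of subsets of $[0,N)$, called edges, each of which is a finite union of half-open intervals and has measure exactly $1$. For a subfamily $F\subseteq\F$, let $\deg_F(x)$ be the number of edges of $F$ containing the point $x$. The \emph{density} of $F$ is
\[
\kappa(F)=\frac{|F|}{N}=\frac1N\int_0^N\deg_F(x)\,dx .
\]
A transversal of $F$ is a finite set of points meeting every edge of $F$. The \emph{greedy algorithm} builds one by repeatedly choosing a point that lies in the largest number of edges not yet met. All functions on $[0,N)$ that we consider are step functions.

\subsection{Proof overview}
A fractional transversal turns $H$ into an interval system of density at most $d$. Choosing $tN$ random points divides the expected density by about $e^t$, so $N\log d$ points bring it down to $1$. This is the classical bound. We save about $N\log B$ points, where $B=(\log\log d)^{1/2-o(1)}$.

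\emph{Random thinning.} We spend almost the whole budget on random points. A family of edges with an unusually large union is unusually unlikely to avoid them. A first-moment count turns this into a lower bound: every small family of surviving edges overlaps almost as much as independent random sets would.

\emph{Cleaning.} We next choose points whose degree exceeds $1+\eps$ times the current density. Each such point is slightly better than a random one, so a long run of them gives the saving. Otherwise we reach a nearly regular family, in which the total overlap is barely larger than for random sets. The lower bound from the first step applies in particular to families with only tiny pairwise intersections. Tiny intersections therefore account for nearly all of the overlap.

\emph{Finishing.} We thin again, down to density $B$. At each point we count surviving edges that are pairwise almost disjoint, and we put weight on the points where this count is exceptionally large. Such points are rare, but the survival of a given edge makes each of its points much more likely to be one. The counts at different points of an edge are almost uncorrelated. We obtain a fractional transversal of almost all survivors with weight $O(N/\log B)$. Finishing then costs $O(N)$ points instead of $N\log B$.

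\subsection{Relation to prior work}
The cleaning step is taken from the proof of Yu and Zhang~\cite{YZ}, who delete vertices of high degree until they either win outright or reach a nearly regular hypergraph. They credit the idea to Dhawan, Janzer and Methuku~\cite{DJM}. Passing to a random induced subhypergraph, as we do to deduce Theorem~\ref{thm:ind}, is standard~\cite{Sp,DLR}. Claim~\ref{claim:bk} is an approximate form of the van den Berg--Kesten inequality~\cite{BK}. The upper bound in Theorem~\ref{thm:turan} is a variant of the random constructions of Frankl and R\"odl~\cite{FR85a} and Sidorenko~\cite{Si97}.

That small intersections make covering easier is the principle behind the R\"odl nibble~\cite{FR85b}. The work following~\cite{YZ}, on list coloring~\cite{DMV} and on fractional coloring~\cite{DLMVY,YZ2}, likewise starts from an assumption on short cycles. The new point here is that enough local sparsity can be derived in an arbitrary hypergraph, by Lemmas~\ref{lem:thin} and~\ref{lem:close}, and that this weak averaged form of sparsity can be used, by Lemma~\ref{lem:finish}. Our results do not improve the constant of~\cite{YZ} for uncrowded hypergraphs.

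\subsection{Structure of the paper}
Section~\ref{sec:lemmas} fixes the parameters and proves four lemmas about interval systems. Section~\ref{sec:proofs} assembles them into a proof of Theorem~\ref{thm:cover} and then derives Theorems~\ref{thm:ind} and~\ref{thm:turan}. Section~\ref{sec:open} discusses the remaining gaps.

\section{Auxiliary lemmas}\label{sec:lemmas}

Let $B$ be a sufficiently large real number, and put
\[
M=\log B,\quad J=\lceil 4BM\rceil,\quad \eps=\frac1{B^2M},\quad K_*=\exp(3B^2M^2),\quad \delta=K_*^{-3},\quad \theta=\eps\delta .
\]
Throughout this section we assume that
\begin{equation}\label{eq:assume}
\log d\geq K_*^4\qquad\text{and}\qquad \theta N\geq4,
\end{equation}
and we set $L=\log(2d/K_*)$. Each of $B$, $J$, $M^{2J}$ and $1/\eps$ is $K_*^{o(1)}$ as $B\to\infty$. Hence
\begin{equation}\label{eq:params}
J\delta\log K_*\leq\log2,\qquad 4M^{2J}K_*^2\,\delta\log K_*\leq\frac1B,\qquad L\eps\theta\geq4\log\frac{eK_*}{\theta}.
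\end{equation}
Two edges $f,g$ are \emph{close}, written $f\sim g$, if $\mu(f\cap g)>\delta$. In particular $f\sim f$. A family is \emph{scattered} if no two distinct members are close.

We begin with the usual analysis of the greedy algorithm, allowing some exceptional edges.

\begin{lemma}\label{lem:greedy}
Let $F$ be an interval system, and let $w\geq0$ be a function with $\int w=W$ such that $\int_f w\geq1$ for all but at most $Z$ edges $f\in F$. Then, for every $t\geq0$, the greedy algorithm uses at most $tW+Z+e^{-t}|F|+1$ points.
\end{lemma}

\begin{proof}
We may assume $Z<|F|$, so that $W\geq1$. Let $F_i$ be the family of edges not yet met after $i$ steps. Since $\int w\deg_{F_i}\geq|F_i|-Z$, some point has degree at least $(|F_i|-Z)/W$. Each step therefore multiplies $\max\{|F_i|-Z,0\}$ by at most $1-1/W$. After $\lceil tW\rceil$ steps at most $Z+e^{-t}|F|$ edges remain, and every further step removes at least one.
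\end{proof}

The next lemma says that the edges surviving a long random thinning cannot be arranged too disjointly.

\begin{lemma}\label{lem:thin}
Let $\F$ be an interval system of density at most $d$. Choose $\lceil LN\rceil$ independent uniform points of $[0,N)$, and let $\F_1$ consist of the edges containing none of them. With probability at least $1/8$, we have $\kappa(\F_1)\leq K_*$, and every $G\subseteq\F_1$ with $|G|\leq\theta N$ satisfies
\begin{equation}\label{eq:overlap}
\sum_{\{f,g\}\in\binom G2}\mu(f\cap g)\geq\frac{|G|^2}{2N}-\eps\theta^2N .
\end{equation}
\end{lemma}

\begin{proof}
We have $\E\kappa(\F_1)\leq de^{-L}=K_*/2$, so $\kappa(\F_1)>K_*$ has probability at most $1/2$.

Suppose that $G\subseteq\F$ has $zN$ edges, where $0<z\leq\theta$, and violates \eqref{eq:overlap}. By the Bonferroni inequality, its union has measure at least $uN$, where $u=z-z^2/2+\eps\theta^2$. Since $z\leq\theta\leq\eps$,
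\[
-\log(1-u)\geq u+\frac{u^2}2\geq z+\eps\theta^2-\frac{z^3}2\geq z+\frac{\eps\theta^2}2 .
\]
Thus $G\subseteq\F_1$ with probability at most $\exp(-LN(z+\eps\theta^2/2))$. The number of subfamilies of size $zN$ is at most
\[
\left(\frac{ed}{z}\right)^{zN}\leq\exp\left(LNz+\theta N\log\frac{eK_*}{\theta}\right).
\]
By the last inequality in \eqref{eq:params}, the product of these two bounds is at most $e^{-\theta N}$. There are at most $\theta N$ possible sizes, so \eqref{eq:overlap} fails with probability at most $\theta Ne^{-\theta N}\leq1/e$. Finally, $1-1/2-1/e>1/8$.
\end{proof}

In a nearly regular family, this lower bound leaves almost no room for close pairs.

\begin{lemma}\label{lem:close}
Let $F$ have density $K>0$ and maximum degree at most $(1+\eps)K$. Suppose that \eqref{eq:overlap} holds for every $G\subseteq F$ with $|G|\leq\theta N$. Then
\begin{equation}\label{eq:close}
\sum_{f\in F}\ \sum_{g\in F:\,g\sim f}\mu(f\cap g)\leq7\eps K^2N .
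\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the sum of $\mu(f\cap g)$ over the ordered pairs $(f,g)\in F^2$ that are not close. Put $j=\lfloor\theta N\rfloor$, and choose $f_1,\dots,f_j$ independently and uniformly from $F$. Discard every $f_i$ that is close to an earlier term, and let $G$ be the remaining family. Its members are distinct, and it is scattered.

For each $f\in F$ we have $\sum_g\mu(f\cap g)=\int_f\deg_F\leq2K$. So $f$ is close to at most $2K/\delta$ of the $KN$ edges, and
\[
\E|G|\geq j-\binom j2\frac{2}{\delta N}\geq(1-\eps)j .
\]
Take expectations in \eqref{eq:overlap} and apply Jensen's inequality. Since $G$ is scattered,
\[
\frac{j^2}{2}\cdot\frac{S}{K^2N^2}\geq\frac{(1-\eps)^2j^2}{2N}-\eps\theta^2N .
\]
By \eqref{eq:assume} we have $\theta^2N\leq2j^2/N$, and hence $S\geq(1-6\eps)K^2N$. On the other hand, the sum of $\mu(f\cap g)$ over all ordered pairs equals $\int\deg_F^2\leq(1+\eps)K^2N$. Subtracting gives \eqref{eq:close}.
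\end{proof}

We now show that \eqref{eq:close} is enough to save $\log B-O(1)$ points per unit length.

\begin{lemma}\label{lem:finish}
Let $F$ have density $K\in[B,K_*]$ and maximum degree at most $2K$, and suppose that \eqref{eq:close} holds. Choose the points of a Poisson process $\Pi$ of intensity $\lambda=\log(K/B)$ on $[0,N)$, and then apply the greedy algorithm to the edges not yet met. The expected total number of points is at most $(\lambda+49)N+1$.
\end{lemma}

\begin{proof}
An edge \emph{survives} if it misses $\Pi$. This has probability $B/K$. Conditioned on the survival of $g$, the process is distributed as $\Pi\setminus g$.

Let $\nu_x$ be the largest size of a scattered family of surviving edges that contain the point $x$. For an edge $g$, define $\nu_x^g$ in the same way, using only edges that are not close to $g$.

\begin{claim}\label{claim:bk}
For every edge $g$, every point $x\in g$, and every $0\leq i\leq J$,
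\[
\P(g\text{ survives and }\nu_x^g\geq i)\leq\frac{2B}{K}\,\P(\nu_x\geq i).
\]
\end{claim}

\begin{proof}
Expose $\Pi\setminus g$ first. Suppose that it misses a scattered family of $i$ edges through $x$, none of them close to $g$, and fix such a family. Its union meets $g$ in measure at most $i\delta$. By \eqref{eq:params}, it also misses $\Pi\cap g$ with probability at least $e^{-\lambda i\delta}\geq1/2$. Hence $\P(\nu_x\geq i)\geq\frac12\P(\nu_x^g\geq i\mid g\text{ survives})$.
\end{proof}

If $\nu_x\geq J$, then at least $J$ edges $g\ni x$ survive and satisfy $\nu_x^g\geq J-1$. Summing Claim~\ref{claim:bk} over the at most $2K$ edges through $x$ gives
\[
J\,\P(\nu_x\geq J)\leq4B\,\P(\nu_x\geq J-1).
\]
Since $J\geq4BM$, there is a least integer $j=j(x)\in[1,J]$ such that
\[
\P(\nu_x\geq j)\leq\frac1M\,\P(\nu_x\geq j-1).
\]
Put $p(x)=\P(\nu_x\geq j(x)-1)$. The minimality of $j(x)$ gives
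\begin{equation}\label{eq:p}
p(x)\geq M^{-J},\qquad\text{and}\qquad\P(\nu_x\geq j(x)-2)\leq Mp(x)\ \text{ if }j(x)\geq2 .
\end{equation}
Define the random weight function
\[
w(x)=\frac{\mathbf 1[\nu_x\geq j(x)]}{p(x)} .
\]
By the choice of $j(x)$,
\begin{equation}\label{eq:cost}
\E\int_0^N w\leq\frac NM .
\end{equation}

We show that $4w$ gives weight at least $1$ to almost every surviving edge. Call $f$ \emph{good} if
\[
\sum_{g\sim f}\mu(f\cap g)\leq\frac{K}{4BM}.
\]
By \eqref{eq:close}, at most $28\eps BMKN=28KN/B$ edges are not good. In expectation, at most $28N$ of them survive.

Fix a good edge $f$. For $x\in f$, let $A_x$ be the event $\{\nu_x^f\geq j(x)-1\}$, and put
\[
Y=\int_f\frac{\mathbf 1[A_x]}{p(x)}\,dx .
\]

\begin{claim}\label{claim:moments}
For the unconditioned process $\Pi$, we have $\E Y\geq1/2$ and $\Var Y\leq1/B$.
\end{claim}

\begin{proof}
Let $c(x)$ be the number of edges through $x$ that are close to $f$. If $j(x)=1$, then $\P(A_x)=p(x)=1$. Now let $j(x)\geq2$, and suppose that $\nu_x\geq j(x)-1$ but $A_x$ fails. Then a scattered family of $j(x)-1$ surviving edges through $x$ contains an edge $g\sim f$. This $g$ survives and satisfies $\nu_x^g\geq j(x)-2$. Claim~\ref{claim:bk} and \eqref{eq:p} give
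\[
p(x)-\P(A_x)\leq c(x)\cdot\frac{2B}K\cdot Mp(x).
\]
Since $\int_f c=\sum_{g\sim f}\mu(f\cap g)\leq K/(4BM)$, it follows that $\E Y\geq1/2$.

For the variance, let $U_x$ be the union of the edges through $x$ that are not close to $f$. Then $\mu(U_x)\leq2K$, and $A_x$ is determined by $\Pi\cap U_x$. Given $x,x'\in f$, let $A^*$ be the event that $A_x$ holds when $\Pi$ is replaced by $\Pi\setminus U_{x'}$. We have $A_x\subseteq A^*$, and $A^*$ is independent of $A_{x'}$. Moreover, $A^*\setminus A_x$ can occur only if $\Pi$ meets $U_x\cap U_{x'}$. Therefore
\[
\Cov(\mathbf 1[A_x],\mathbf 1[A_{x'}])\leq\P(A^*)-\P(A_x)\leq\lambda\,\mu(U_x\cap U_{x'}).
\]
A point $y$ lies in $U_{x'}$ only if $x'$ belongs to an edge through $y$ that is not close to $f$. There are at most $2K$ such edges, and each meets $f$ in measure at most $\delta$. Integrating over $y\in U_x$ gives
\[
\int_f\mu(U_x\cap U_{x'})\,dx'\leq4K^2\delta .
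\]
By \eqref{eq:p} and \eqref{eq:params}, we conclude that $\Var Y\leq4M^{2J}\lambda K^2\delta\leq1/B$.
\end{proof}

Suppose that $A_x$ holds for $\Pi$. The $j(x)-1$ edges witnessing it, together with $f$, form a scattered family of $j(x)$ edges through $x$, and they all miss $\Pi\setminus f$. So the value of $\int_f w$ computed from $\Pi\setminus f$ is at least $Y$. By Claim~\ref{claim:moments} and Chebyshev's inequality,
\[
\P\left(\int_f w<\frac14\ \middle|\ f\text{ survives}\right)\leq\P\left(Y<\frac14\right)\leq\frac{16}B .
\]

Let $F'$ be the family of surviving edges, and let $Z$ count those with $\int_f w<1/4$. Then $\E|F'|=BN$ and $\E Z\leq28N+16N$. Apply Lemma~\ref{lem:greedy} to $F'$, with weight function $4w$ and $t=M$. By \eqref{eq:cost}, the expected number of greedy points is at most
\[
4M\cdot\frac NM+44N+\frac{BN}{B}+1=49N+1 .
\]
Adding $\E|\Pi|=\lambda N$ completes the proof.
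\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We first prove Theorem~\ref{thm:cover}. We may assume that $\eta<1/2$ and that $H$ has an edge. Set
\[
B=(\log\log d)^{(1-\eta)/2}.
\]
For large $d$ we have $12B^2M^2\leq\log\log d$, which is the first condition in \eqref{eq:assume}.

\subsection*{Reduction to interval systems}
Replacing $H$ by $T$ disjoint copies multiplies both $N$ and the number of edges by $T$. A transversal of the union restricts, on some copy, to a transversal of at most $1/T$ times its size. Since $N\geq1$, taking $T=\lceil4/\theta\rceil\leq\log d$ allows us to assume that $\theta N\geq4$.

Partition $[0,N)$ into half-open intervals, one for each vertex, with lengths given by the fractional transversal. The intervals belonging to an edge have total length at least $1$. Shrink their union to a finite union of half-open intervals of total length exactly $1$. This defines an interval system $\F$ of density at most $d$. Replacing each point by the vertex whose interval contains it turns a transversal of $\F$ into a transversal of $H$.

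\subsection*{Thinning, cleaning and finishing}
At each moment, $F$ denotes the family of edges of $\F$ that contain no chosen point.

\begin{alg}\label{alg:main}
Starting from the empty set, choose points as follows.
\begin{enumerate}
\item Choose $\lceil LN\rceil$ independent uniform points.
\item While $\kappa(F)>B$ and some point $x$ has $\deg_F(x)>(1+\eps)\kappa(F)$, choose such a point.
\item If now $\kappa(F)>B$, choose the points of a Poisson process of intensity $\log(\kappa(F)/B)$.
\item Complete the transversal by the greedy algorithm.
\end{enumerate}
\end{alg}

Condition on an outcome of Step~1 that satisfies Lemma~\ref{lem:thin}. Suppose that Step~2 chooses $i$ points and ends with density $K$. Each of these points multiplies the density by at most $1-(1+\eps)/N$, so
\begin{equation}\label{eq:clean}
K\leq K_*\exp\left(-\frac{(1+\eps)i}{N}\right).
\end{equation}

First suppose that $K\leq B$. If $i\geq1$, the density exceeded $B$ before the last point was chosen. In all cases, therefore,
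\[
i\leq\frac{N\log(K_*/B)}{1+\eps}+1\leq N\left(\log\frac{K_*}B-\log B\right)+1,
\]
where we used $\frac\eps2\log(K_*/B)\geq M=\log B$. By Lemma~\ref{lem:greedy} with $w\equiv1$ and $t=\log B$, Step~4 uses at most $N(\log B+1)+1$ points. Since $L+\log K_*=\log(2d)$, the total is at most
\[
N\left(\log\frac{2d}B+1\right)+3 .
\]

Now suppose that $K>B$. Then \eqref{eq:clean} gives $i\leq N\log(K_*/K)$, and at the end of Step~2 the family $F$ has maximum degree at most $(1+\eps)K$. It is a subfamily of $\F_1$, so Lemma~\ref{lem:close} gives \eqref{eq:close}, and Lemma~\ref{lem:finish} applies. The expected total number of points is at most
\[
LN+1+N\log\frac{K_*}K+N\left(\log\frac KB+49\right)+1=N\left(\log\frac{2d}B+49\right)+2 .
\]

In both cases the conditional expectation is at most $(\log(d/B)+51)N$. By Markov's inequality and Lemma~\ref{lem:thin}, Algorithm~\ref{alg:main} returns a transversal of size at most
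\[
(\log d-\log B+52)N\leq\bigl(\log d-(\tfrac12-\eta)\log\log\log d\bigr)N
\]
with probability at least $1/(8(\log d+52))$, provided that $d$ is large.

An optimal fractional transversal can be computed by linear programming. The algorithm itself only samples points and compares degrees, since the function $w$ appears only in the analysis. Repeating it $O(\log d)$ times therefore succeeds with constant probability, in time polynomial in the input size and $\log d$. This proves Theorem~\ref{thm:cover}.\qed

\subsection*{From transversals to independent sets}
We now prove Theorem~\ref{thm:ind}, assuming as we may that $\eta<1/2$. Put $a=r^{1/3}$ and $p=(e^a/d)^{1/r}$. Then $p\leq1$, because $d\geq2^r$. Keep each vertex of $H$ independently with probability $p$. In expectation, the induced subhypergraph has $pn$ vertices and $e^apn/(r+1)$ edges.

Let $H'$ be the disjoint union of $T$ independent samples. By the law of large numbers, for large $T$ there is an outcome in which $H'$ has $n'\geq(1-r^{-2})Tpn$ vertices and at most $e^{a+1}n'/(r+1)$ edges. Give every vertex weight $1/(r+1)$, and apply Theorem~\ref{thm:cover} with $e^{a+1}$ in place of $d$ and $\eta/2$ in place of $\eta$. We obtain
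\[
\tau(H')\leq\frac{a+1-b}{r+1}\,n',\qquad\text{where}\quad b=\frac{1-\eta}2\log\log(a+1).
\]
The complement of a transversal is independent, and $\alpha(H')\leq T\alpha(H)$. Since $a^2/r\to0$,
\[
d\left(\frac{\alpha(H)}n\right)^r\geq e^a(1-r^{-2})^r\left(1-\frac{a+1-b}{r+1}\right)^r\geq e^{\,b-1-o(1)} .
\]
As $b=\frac{1-\eta}2\log\log r-O(1)$, the right-hand side exceeds $(\log r)^{1/2-\eta}$ for large $r$. This proves Theorem~\ref{thm:ind}.\qed

\subsection*{Tur\'an densities}
It remains to prove Theorem~\ref{thm:turan}. For $s\geq k^2$ we have
\begin{equation}\label{eq:binom}
\binom{s-1}{k-1}\leq\frac{(s-1)^{k-1}}{(k-1)!}\leq2\binom{s-1}{k-1},
\end{equation}
because $\prod_{i=0}^{k-2}\bigl(1-\frac{i}{s-1}\bigr)\geq1-\binom{k-1}2/(s-1)\geq\frac12$.

\emph{Lower bound.} An extremal $n$-vertex hypergraph has independence number at most $s-1$ and average degree $(t(s,k)+o(1))n^{k-1}/(k-1)!$, which tends to infinity with $n$. Theorem~\ref{thm:ind}, with $r=k-1$ and $\eta/2$ in place of $\eta$, gives
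\[
t(s,k)\,\frac{(s-1)^{k-1}}{(k-1)!}\geq(\log(k-1))^{(1-\eta)/2}.
\]
The lower bound now follows from \eqref{eq:binom}.

\emph{Upper bound.} First let $k^2\leq s\leq k^3$. Put $Q=\lceil100s^2/k\rceil$ and $h=\lfloor k/2\rfloor$. If we choose $m$ independent random $k$-subsets of $\{1,\dots,Q\}$, a given $(s-k)$-set contains none of them with probability at most $\exp(-m\binom{s-k}k/\binom Qk)$. For large $k$,
\[
\log\binom Q{s-k}=O(s\log k)\qquad\text{and}\qquad\binom{s-k}k\geq\frac14\binom sk=\frac s{4k}\binom{s-1}{k-1}.
\]
By the union bound, there is a $k$-uniform hypergraph $G$ on $\{1,\dots,Q\}$ with no independent set of size $s-k$ and with edge density $O(k\log k)/\binom{s-1}{k-1}$.

Split $n$ vertices into $Q$ nearly equal classes. Take as edges
\begin{enumerate}
\item[(i)] all $k$-sets that meet at most $k-h$ classes;
\item[(ii)] all $k$-sets that meet $k$ classes forming an edge of $G$.
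\end{enumerate}
If an $s$-set meets at most $s-h$ classes, then in any ordering $h$ of its vertices repeat an earlier class. These vertices and the first vertices of their classes number at most $2h\leq k$, so the set contains an edge of type (i). Any other $s$-set meets at least $s-k$ classes and contains an edge of type (ii).

As $n\to\infty$, the density of type (ii) is at most that of $G$, and the density of type (i) is at most
\[
2^k\left(\frac kQ\right)^h\leq2\left(\frac k{5s}\right)^{k-1}\leq\binom{s-1}{k-1}^{-1}.
\]
This proves the upper bound for $s\leq k^3$.

For $s>k^3$, put $q=\lfloor(s-1)/(k^2-1)\rfloor\geq k$. A disjoint union of $q$ equal copies of the construction for $k^2$ gives $t(s,k)\leq q^{1-k}t(k^2,k)$. By \eqref{eq:binom},
\[
\binom{s-1}{k-1}\leq2(q+1)^{k-1}\binom{k^2-1}{k-1}\leq2e\,q^{k-1}\binom{k^2-1}{k-1}.
\]
Multiplying the two inequalities completes the proof of Theorem~\ref{thm:turan}.\qed

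\section{Open problems and concluding remarks}\label{sec:open}

The saving in Theorem~\ref{thm:cover} cannot exceed $2\log\log d$. To see this, let $d$ be a large integer, and put $k=\lceil\log^2d\rceil$ and $t=\log d-2\log\log d$. Choose $dN$ independent random $k$-subsets of a set of size $kN$, where $N$ is a large integer. The constant weight $1/k$ is a fractional transversal of total weight $N$. A fixed set of $\lfloor tN\rfloor$ vertices misses each edge with probability at least $e^{-t-2}$, so it is a transversal with probability at most $\exp(-e^{-2}N\log^2d)$. There are only $\exp(O(N\log d\log\log d))$ such sets. Hence some outcome has $\tau>tN$.

We have not determined the true size of the saving, and the two bounds in Theorem~\ref{thm:turan} remain far apart. The exponent $1/2$ arises because $\eps$ must be about $B^{-2}$, which forces $\log K_*$ to be about $B^2$. We expect that it can be raised to $1$.

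\begin{conj}\label{conj}
There is an absolute constant $c>0$ such that, for all large $r$, every $n$-vertex $(r+1)$-uniform hypergraph $H$ with average degree $d\geq2^r$ satisfies
\[
\alpha(H)\geq\left(\frac{c\log r}{d}\right)^{1/r}n .
\]
\end{conj}

Heuristically, $\log r$ is the gain that the random greedy algorithm achieves on the construction in Theorem~\ref{thm:turan}. The further factor $r$ between Conjecture~\ref{conj} and that construction resembles the gap between the greedy and first-moment thresholds for uncrowded hypergraphs, which is still open.

Finally, our proof treats all vertices as equally expensive. It would be interesting to extend Theorem~\ref{thm:cover} to weighted set cover, where the best approximation ratio we know of improves on the harmonic number $\sum_{i\leq\Delta}1/i$ only by a term tending to zero~\cite{GLL}.

\begin{thebibliography}{99}

\bibitem{AKPSS} M. Ajtai, J. Koml\'os, J. Pintz, J. Spencer and E. Szemer\'edi, \emph{Extremal uncrowded hypergraphs}, J. Combin. Theory Ser. A \textbf{32} (1982), 321--335.

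\bibitem{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{BK} J. van den Berg and H. Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. \textbf{22} (1985), 556--569.

\bibitem{dC} D. de Caen, \emph{Extension of a theorem of Moon and Moser on complete subgraphs}, Ars Combin. \textbf{16} (1983), 5--10.

\bibitem{CT} Y. Caro and Z. Tuza, \emph{Improved lower bounds on $k$-independence}, J. Graph Theory \textbf{15} (1991), 99--107.

\bibitem{DJM} A. Dhawan, O. Janzer and A. Methuku, \emph{Independent sets and colorings of $K_{t,t,t}$-free graphs}, arXiv:2511.17191.

\bibitem{DLMVY} A. Dhawan, L. Li, A. Methuku, M.-Q. Vo and K. Yuan, \emph{Random independent sets in uncrowded hypergraphs}, arXiv:2610.08707.

\bibitem{DMV} A. Dhawan, A. Methuku and M.-Q. Vo, \emph{List coloring uncrowded hypergraphs at the shattering threshold}, arXiv:2606.18048.

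\bibitem{DF} R. Duh and M. F\"urer, \emph{Approximation of $k$-set cover by semi-local optimization}, Proc. STOC 1997, 256--264.

\bibitem{DLR} R. A. Duke, H. Lefmann and V. R\"odl, \emph{On uncrowded hypergraphs}, Random Structures Algorithms \textbf{6} (1995), 209--212.

\bibitem{FR85a} P. Frankl and V. R\"odl, \emph{Lower bounds for Tur\'an's problem}, Graphs Combin. \textbf{1} (1985), 213--216.

\bibitem{FR85b} P. Frankl and V. R\"odl, \emph{Near perfect coverings in graphs and hypergraphs}, European J. Combin. \textbf{6} (1985), 317--326.

\bibitem{FY} M. F\"urer and H. Yu, \emph{Packing-based approximation algorithm for the $k$-set cover problem}, Proc. ISAAC 2011.

\bibitem{GLL} A. Gupta, E. Lee and J. Li, \emph{A local search-based approach for set covering}, Proc. SOSA 2023.

\bibitem{Jo} D. S. Johnson, \emph{Approximation algorithms for combinatorial problems}, J. Comput. System Sci. \textbf{9} (1974), 256--278.

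\bibitem{Lo} L. Lov\'asz, \emph{On the ratio of optimal integral and fractional covers}, Discrete Math. \textbf{13} (1975), 383--390.

\bibitem{Pi} O. Pikhurko, \emph{Constructions of Tur\'an systems that are tight up to a multiplicative constant}, Adv. Math. \textbf{464} (2025), 110148.

\bibitem{Si95} A. Sidorenko, \emph{What we know and what we do not know about Tur\'an numbers}, Graphs Combin. \textbf{11} (1995), 179--199.

\bibitem{Si97} A. Sidorenko, \emph{Upper bounds for Tur\'an numbers}, J. Combin. Theory Ser. A \textbf{77} (1997), 134--147.

\bibitem{Sp} J. Spencer, \emph{Tur\'an's theorem for $k$-graphs}, Discrete Math. \textbf{2} (1972), 183--186.

\bibitem{St} S. K. Stein, \emph{Two combinatorial covering theorems}, J. Combin. Theory Ser. A \textbf{16} (1974), 391--397.

\bibitem{Tr} L. Trevisan, \emph{Non-approximability results for optimization problems on bounded degree instances}, Proc. STOC 2001, 453--461.

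\bibitem{YZ} J. Yu and J. Zhang, \emph{On independent sets in uncrowded uniform hypergraphs}, arXiv:2606.18171.

\bibitem{YZ2} J. Yu and J. Zhang, \emph{Random independent sets in triangle-free and linear Berge-$C_4$-free hypergraphs}, arXiv:2610.06499.

\end{thebibliography}

\end{document}
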